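\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Singular cones and nonlocal minimal graphs]{Singular cones and Bernstein-type counterexamples\\ for nonlocal minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse, under a strictness assumption, of the De Giorgi-type theorem of Figalli and Valdinoci: every strictly foliated singular cone in $\R^n$ gives rise to a non-affine entire nonlocal minimal graph over $\R^n$. The cone needs no symmetry, and the kernel may be standard or anisotropic. As an application, for every $s\in(0,1)$ we find a smooth positive kernel of order $s$ for which Bernstein's theorem already fails over $\R^4$.
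\end{abstract}

\maketitle

\section{Introduction}

Fix $s\in(0,1)$. A ``kernel'' on $\R^m$ is a function $K(X)=k(X/|X|)\,|X|^{-m-s}$, with $k$ smooth, even and positive on the unit sphere. The choice $k\equiv1$ is the ``standard kernel'' of \cite{CRS}. We set
$$L(F,G):=\iint_{F\times G}K(X-Y)\,dX\,dY,\qquad {\rm Per}_K(E,\Omega):=L(E\cap\Omega,E^c)+L(E\setminus\Omega,\Omega\setminus E).$$
A set $E$ is a ``minimizer'' in $\Omega$ if, for every bounded Lipschitz $\Omega'\subset\Omega$, the quantity ${\rm Per}_K(E,\Omega')$ is finite and least among the sets that agree with $E$ outside $\Omega'$. A ``$K$-minimal graph over $\R^n$'' is a minimizer in $\R^{n+1}$ of the form $\{(x,\tau):\tau<u(x)\}$, with $u:\R^n\to\R$. The ``$K$-mean curvature'' is the principal value
$$H_K[E](X):=\int\big(\chi_{E^c}-\chi_E\big)(Y)\,K(X-Y)\,dY.$$
If $K$ is a kernel on $\R^{n+1}$, its marginal $K'(x):=\int K(x,\tau)\,d\tau$ is a kernel on $\R^n$, and $H_K[F\times\R]=H_{K'}[F]$. The marginal of the standard kernel is a multiple of the standard kernel.

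For the standard kernel, Figalli and Valdinoci \cite{FV} extended a theorem of De Giorgi \cite{DG}: if $\R^n$ contains no singular minimizing cone, then all minimal graphs over $\R^n$ are affine. This applies for $n\le2$ by \cite{SV}, for $n=3$ and small $s$ by \cite{T}, and for $n\le7$ and $s$ close to $1$ by \cite{CV}. In the opposite direction, del Pino and Wei \cite{dPW} constructed a non-affine graph over $\R^8$ from the Simons cone, for every $s$. Palatucci \cite{P} proved that a Lawson cone in $\R^7$ is minimizing for small $s$, and graphs over $\R^7$ based on Lawson cones are announced in \cite{GQWZ}. These constructions concern specific, highly symmetric cones, as do the classical ones of Bombieri, De Giorgi and Giusti \cite{BDG}, Simon \cite{S}, and Mooney and Yang \cite{MY}.

Our first result is a general principle in this direction. We call a cone $\C\subset\R^n$ ``strictly foliated'' for $K'$ if $\C=\{d<0\}$, where $d\in C^\infty(\R^n\setminus\{0\})$ changes sign, has nonvanishing gradient, is homogeneous of degree $1+\gamma$ for some $\gamma\in(0,n-1)$, and satisfies
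\begin{equation}\label{SF}
d(x)\,h(x)\ge c\,d(x)^2\,|x|^{-1-\gamma-s},\qquad\text{where }\ h(x):=H_{K'}\big[\{d<d(x)\}\big](x),
\end{equation}
for some $c>0$. This is the strict form of the usual calibration criterion for minimality \cite{Ca}. By continuity, it forces $h=0$ on $\partial\C\setminus\{0\}$. The quartic foliation used in \cite{P} is of this kind.

\begin{theorem}\label{T1}
Let $n\ge3$ and let $K$ be a kernel on $\R^{n+1}$ with $K(x,-\tau)=K(x,\tau)$. Let $\C\subset\R^n$ be strictly foliated for $K'$, and not a half-space. Then there is a locally bounded function $u:\R^n\to\R$ whose subgraph $E$ is a $K$-minimal graph, and $E/R\to\C\times\R$ in $L^1_{\rm loc}$ as $R\to\infty$. In particular, $u$ is not affine.
\end{theorem}

For the standard kernel $u$ is smooth by \cite{CC}, and Theorem \ref{T1} is a converse of the theorem of \cite{FV} within the class of strictly foliated cones. Our second result provides such cones in low dimension.

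\begin{theorem}\label{T2}
For every $s\in(0,1)$ there is a kernel on $\R^4$ for which the cone $\{(\xi,z)\in\R^3\times\R:|z|>|\xi|\}$ is strictly foliated.
\end{theorem}

Together, the two theorems give:

\begin{corollary}\label{Cor}
For every $s\in(0,1)$ there is a kernel $K$ on $\R^5$ that admits a non-affine $K$-minimal graph over $\R^4$.
\end{corollary}

This is a nonlocal counterpart of the result of \cite{MY}, with a different cone and a different proof. We do not determine the critical dimension for the standard kernel. Nor do we treat minimizing cones that are not strictly foliated, or decide whether Corollary \ref{Cor} holds over $\R^3$.

The proof of Theorem \ref{T1} starts from a homogeneous function whose graph is an approximate solution. Its error can be too large to be absorbed by barriers, because it can excite Jacobi fields of the cone that decay more slowly than the positive one. We show that only finitely many such fields matter, and we remove them by a degree argument on the exterior datum. Finite-dimensional obstructions of this type go back to \cite{CHS}.

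Section \ref{S2} contains the nonlinear estimates, and Section \ref{S3} describes the relevant Jacobi fields. Theorem \ref{T1} is proved in Section \ref{S4}. Theorem \ref{T2} and Corollary \ref{Cor} are proved in Section \ref{S5}.

\section{Technical lemmata on minimizers and barriers}\label{S2}

In Sections \ref{S2}--\ref{S4} we work under the assumptions of Theorem \ref{T1}. We write $H=H_K$, $X=(x,\tau)$ and $Y=(y,\tau')$, and we call $\{x=0\}$ the ``axis''. Inclusions are understood up to null sets, and $\overline E$ denotes the support of $\chi_E$.

We say that $E$ is ``inner minimizing'' in a ball $B$ if $L(A,E^c)\le L(A,E\setminus A)$ for all $A\subset E\cap B$. We use three standard facts:
\begin{itemize}
\item minimizers exist in bounded Lipschitz domains;
\item they are compact in $L^1_{\rm loc}$;
\item if $E$ is inner minimizing in $B_t(X)$ and $X\in\overline E$, then $|E\cap B_t(X)|\ge ct^{n+1}$.
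\end{itemize}
These are \cite[Theorems 3.2, 3.3 and 4.1]{CRS}, whose proofs only use two-sided bounds on the kernel; see also \cite{CSV}. Every one-sided statement below has a counterpart for $E^c$.

The first lemma is the Euler--Lagrange inequality. The proof is that of \cite{Ca}.

\begin{lemma}\label{visc}
Let $E$ have locally finite $K$-perimeter and be inner minimizing near $X\in\overline E$. Let $B=B_\varrho(X)$, and let $\Phi\in C^2(\overline B)$ satisfy $\nabla\Phi\ne0$ in $\overline B$ and $\Phi\le\Phi(X)$ in $E\cap B$. Then
$$\int_B\sgn\big(\Phi(Y)-\Phi(X)\big)K(X-Y)\,dY+\int_{B^c}(\chi_{E^c}-\chi_E)(Y)K(X-Y)\,dY\le0.$$
In particular, $H[F](X)\le0$ if $E\subset F$, $X\in\partial F$, and $\partial F$ is smooth near $X$.
\end{lemma}

\begin{proof}
Let $I(Z)$ be the left-hand side with $X$ replaced by $Z$ and with $B$ fixed. Suppose that $I(X)>0$. This persists if we subtract a small multiple of $|Y-X|^2$ from $\Phi$. After doing so, the sets $A:=E\cap B\cap\{\Phi>\Phi(X)-t\}$ have positive measure and shrink to $X$ as $t\searrow0$. Hence $I>0$ in $A$ for small $t$.

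In $\int_AI$, the contribution of $A\times A$ cancels by antisymmetry, and the factor multiplying $K$ equals $-1$ on $A\times(E\setminus A)$. Thus $0<\int_AI\le L(A,E^c)-L(A,E\setminus A)$, a contradiction.
\end{proof}

Next we solve the Dirichlet problem in the cylinder $\Omega_R:=\{|x|<R\}$. For the standard kernel, see \cite{DSV}.

\begin{lemma}\label{Dir}
Let $g$ be continuous in $\{|x|\ge R\}$. There is a unique minimizer $E$ in $\Omega_R$ that equals $\{\tau<g\}$ outside $\Omega_R$ and satisfies $\{\tau<-T\}\subset E\subset\{\tau<T\}$ in $\Omega_R$ for some $T$. It is a subgraph. If $g$ converges locally uniformly, then $T$ can be kept bounded and $E$ converges in $L^1_{\rm loc}$.
\end{lemma}

\begin{proof}
Minimize in $\Omega_R\cap\{|\tau|<T'\}$, with datum $\{\tau<0\}$ in the rest of $\Omega_R$. For a large constant $\Lambda$, let $T:=\Lambda R+\sup_{R\le|x|\le(\Lambda+1)R}|g|$.

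Suppose that the highest point $X$ of $\overline E\cap\overline{\Omega_R}$ is above $T$. Then $E\cap B_{\Lambda R}(X)$ lies in $\Omega_R$ and below $X$. So $E$ is inner minimizing near $X$, and it is touched there from outside by a set of curvature at least $cR^{-s}-C(\Lambda R)^{-s}>0$. This contradicts Lemma \ref{visc}. The lower bound is symmetric. As $T$ is independent of $T'$, the minimizer for one $T'>T$ is a minimizer in $\Omega_R$.

Let $E_1$ and $E_2$ be two solutions, let $E':=E_2+te_{n+1}$ with $t>0$, and let $A:=E_1\setminus E'$. This is a bounded subset of $\Omega_R$. Adding the inequalities
$$L(A,E_1^c)\le L(A,E_1\cap E'),\qquad L(A,E')\le L\big(A,E_1^c\cap (E')^c\big)$$
gives $L(A,E'\setminus E_1)=0$. Since $|E'\setminus E_1|>0$, we get $|A|=0$. This proves uniqueness and the subgraph property.

Finally, changing the exterior datum on a set $N$ changes the energy of every competitor by at most $L(\Omega_R\cap\{|\tau|<T'\},N)$. Continuity therefore follows from compactness and uniqueness.
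\end{proof}

We now estimate the curvature of perturbed level sets of $d$, regarded as a function on $\R^{n+1}$. Since $|\nabla d|$ is comparable to $|y|^\gamma$ and $\gamma<n-1$, summing over dyadic annuli gives
\begin{equation}\label{vol}
\big|\{y\in\R^n:|y|<R,\ |d(y)-\lambda|\le t\}\big|\le C\,t\,R^{n-1-\gamma}\qquad\forall\,\lambda\in\R,\ t,R>0.
\end{equation}
Also, suppose that in suitable orthogonal coordinates a set is the subgraph of $g$ near $0$, with $g(0)=0$. By the evenness of $K$, a small cylinder centered at $0$ contributes to its curvature at $0$ the quantity
\begin{equation}\label{near}
-\int_{|\zeta|<\varrho}\int_{-g(-\zeta)}^{g(\zeta)}K(\zeta,t)\,dt\,d\zeta.
\end{equation}
Because $|g(\zeta)+g(-\zeta)|\le\|g\|_{C^2}|\zeta|^2$, this is a smooth functional of $g\in C^2$.

\begin{lemma}\label{Lip}
Let $x\ne0$ and $f(X)=0$. Assume that $|D^jf|\le\eps|x|^{-j}$ in $B_{|x|/2}(X)$ for $j\le2$, and that $|f(Y)|\le\eps(1+|Y-X|/|x|)^{1+\gamma}$ for all $Y$. If $\eps\le c|x|^{1+\gamma}$, then
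$$\big|H[\{d<d(x)+f\}](X)-h(x)\big|\le C\eps\,|x|^{-1-\gamma-s}.$$
\end{lemma}

\begin{proof}
Rescale so that $|x|=1$. By \eqref{near}, a small cylinder around $X$ contributes $O(\eps)$ to the difference. By \eqref{vol}, the shell $|Y-X|\sim 2^j$ contributes $O(\eps2^{-js})$.
\end{proof}

This proof does not use \eqref{SF}. Now let $\Sigma:=(\partial\C\setminus\{0\})\times\R$, $\nu:=\nabla d/|\nabla d|$ and $\varphi:=1/|\nabla d|$. For $X\in\Sigma$ we define the Jacobi operator
$$\cL f(X):=2\int_\Sigma\Big(f(X)\varphi(X)\,\nu(X)\cdot\nu(Y)-f(Y)\varphi(Y)\Big)K(X-Y)\,d\mathcal H^n_Y.$$
Up to a smooth weight, $\cL$ is symmetric, and locally it is an elliptic pseudodifferential operator of order $1+s$. If $f\le g$ with equality at $X$, then $\cL f(X)\ge\cL g(X)$.

We write $\la Y\ra_t:=(t^2+|Y|^2)^{1/2}$, $\la Y\ra:=\la Y\ra_1$ and $\eta_t:=\la\cdot\ra_t^{1+\gamma}$. For $\mu\in[0,1)$ we set
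$$[f]_\mu:=\max_{j\le3}\,\sup_{y\ne0}\frac{|y|^{j-\mu}\,|D^jf(Y)|}{\la Y\ra^{1+\gamma-\mu}}.$$
The rescalings of $f$ are $f_t(Y):=t^{-1-\gamma}f(tY)$. They satisfy $[f_t]_\mu\le[f]_\mu$ for $t\ge1$.

\begin{lemma}\label{lin}
There is $\kappa_0\in(0,1)$ with the following property. Let $[f]_0\le\eps$, and let $X$ be a point of a fixed ball with $d(X)=f(X)$ and $|x|\ge\eps^{\kappa_0}$. Let $\bar X$ be the point of $\Sigma$ nearest to $X$. Then, for small $\eps$,
$$H[\{d<f\}](X)=\cL f(\bar X)+O(\eps^{1+\kappa_0}).$$
\end{lemma}

\begin{proof}
We choose $\theta>0$ small and then $\kappa_0\ll\theta$; the constants $C$ in the exponents do not depend on them. Let $\mathcal G:=\{|y|\ge\eps^\theta,\ |Y|\le\eps^{-\theta}\}$. We compare $\C\times\R$, whose curvature at $\bar X$ is zero, with $G:=\{d<f\}-w$, where
$$w:=X-\bar X=(f\varphi\nu)(\bar X)+O(\eps^{2-C\kappa_0}).$$

The two sets differ only within distance $|w|$ of $\{|d|\le\eps\eta_1\}$. By \eqref{vol}, the complement of $\mathcal G$ therefore contributes at most
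\begin{equation}\label{out}
C\eps^{1-C\kappa_0}\big(\eps^{\theta(n-1-\gamma)}+\eps^{\theta s}\big)
\end{equation}
to the difference of the curvatures. The same bound holds for its contribution to $\cL f(\bar X)$.

In $\mathcal G$, the boundary of $G$ is the normal graph over $\Sigma$ of a function that vanishes at $\bar X$ and equals $f\varphi-w\cdot\nu$ up to $O(\eps^{2-C\theta})$ in $C^2$. We expand to first order, using \eqref{near} near $\bar X$. The contribution of $\mathcal G$ is then
$$-2\int_{\Sigma\cap\mathcal G}\Big(f\varphi-(f\varphi\nu)(\bar X)\cdot\nu\Big)K(\bar X-Y)\,d\mathcal H^n_Y+O(\eps^{2-C\theta}).$$
All the errors are $O(\eps^{1+\kappa_0})$.
\end{proof}

Taking $f$ constant and using \eqref{SF}, we get
\begin{equation}\label{one}
\cL1\ge c\,|x|^{-1-\gamma-s}.
\end{equation}
The next lemma gives barriers near the axis, around any small Jacobi field.

\begin{lemma}\label{bar}
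There is $r_0\in(0,1)$ such that $\cL\eta_1>0$ in $\Sigma\cap\{|x|\le r_0\la X\ra\}$ and the following holds. Let $\mu\in(0,1)$ and $\kappa:=\mu\kappa_0/2$. Assume that $\cL F=0$, that $[F]_\mu\le\eps$ with $\eps$ small, and that $\delta\ge\eps^{1+\kappa}$. Then $\pm H[\{d<F\pm\delta\eta_1\}]>0$ at all boundary points $X$ with $|x|\le r_0\la X\ra$.
\end{lemma}

\begin{proof}
We treat the upper sign. After rescaling by $\la X\ra$, the weight is $\eta_t$ with $t\le1$, and $\la X\ra_t=1$. Let $r:=|x|$ and let $\theta$ be a small constant.

Suppose first that $\eps r^\mu\le\theta\delta$ and $r\le2r_0$. Then $d(x)\in[\delta/2,2\delta]$, and so $\delta\le Cr^{1+\gamma}$. Lemma \ref{Lip} applies to $F-F(X)+\delta(\eta_t-1)$, with parameter $C(\theta+r)\delta$. By \eqref{SF}, the curvature is at least $c\delta r^{-1-\gamma-s}$ if $\theta$ and $r_0$ are small. Taking $F=0$, letting $\delta\searrow0$ and using Lemma \ref{lin}, we also find $\cL\eta_t\ge cr^{-1-\gamma-s}$ for $r\le2r_0$.

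Suppose now that $\eps r^\mu>\theta\delta$ and $r\le r_0$. Then $\delta\le C\eps$ and $r\ge(\theta\eps^\kappa)^{1/\mu}\gg\eps^{\kappa_0}$. By Lemma \ref{lin}, the curvature equals $\delta\,\cL\eta_t(\bar X)+O(\eps^{1+\kappa_0})$. This is positive because $\kappa<\kappa_0$.
\end{proof}

\section{A remark on Jacobi fields of slow growth}\label{S3}

We first find a positive Jacobi field of the cone.

\begin{lemma}\label{pos}
There are $0<\beta_0<\beta<\gamma$, with $\beta_0>\beta-1$, and smooth positive functions $q$ and $q_0$ on $\R^n\setminus\{0\}$, homogeneous of degrees $\gamma-\beta$ and $\gamma-\beta_0$, such that $\cL q=0$ and $\cL q_0<0$.
\end{lemma}

\begin{proof}
Consider functions of $x$ that are homogeneous of degree $m\in[0,\gamma]$. On these, $\cL$ induces an elliptic operator on the compact manifold $\partial\C\cap\partial B_1$, with negative kernel off the diagonal. By the Krein--Rutman theorem it has a principal eigenvalue $\lambda(m)$, with a smooth positive eigenfunction.

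By comparison, $\pm\lambda(m)>0$ if and only if $\pm\cL g>0$ for some positive $g$ of degree $m$. Hence both conditions are open in $m$. By \eqref{one}, $\lambda(0)>0$. Since $\nu$ is not constant, $\cL(1/\varphi)<0$, and so $\lambda(\gamma)<0$. We take $\gamma-\beta:=\inf\{m:\lambda(m)<0\}$, and a slightly larger degree $\gamma-\beta_0$ where $\lambda<0$. Then we extend the two eigenfunctions off $\partial\C$.
\end{proof}

Since $K$ is even in $\tau$, the function $f_*:=-\tau q(x)$ also solves $\cL f_*=0$. It satisfies $(f_*)_t=t^{-\beta}f_*$. We fix $\mu:=\min\{1,\gamma-\beta\}/2$, and $\kappa$ as in Lemma \ref{bar}.

For $b\in(0,\gamma)$, let $\mathcal X_b$ be the Banach space of smooth solutions of $\cL f=0$ on $\Sigma$ with $\|f\|_b:=\sup|f|/\la X\ra^{1+\gamma-b}<\infty$.

\begin{lemma}\label{fin}
There is $a$ with $\beta<a<\min\{\gamma,\beta(1+\kappa)\}$ such that $\V:=\mathcal X_a$ is finite dimensional. It is spanned by the real and imaginary parts of sums of terms
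$$|x|^{1+\gamma-\alpha}(\log|x|)^j\,g(x/|x|),\qquad a<{\rm Re}\,\alpha\le1+\beta,$$
with $g$ smooth. In particular, its elements do not depend on $\tau$. Moreover, if $p\in\V$ and $|p|\le C|X|^{1+\gamma-a}$ on all of $\Sigma$, then $p=0$.
\end{lemma}

\begin{proof}
Let $b:=\beta/2$, and let $|f|_*:=\sup|f|/\eta_1$. We claim that for $f\in\mathcal X_b$ this supremum can be restricted to $\{|x|\ge r_0\la X\ra\}$. By \eqref{one}, $\cL(|x|^{-\sigma})>0$ for small $\sigma>0$. For $\theta>0$, a positive maximum of $\pm f/(\eta_1+\theta|x|^{-\sigma})$ is attained, and by Lemma \ref{bar} it is not attained where $|x|\le r_0\la X\ra$. Letting $\theta\searrow0$ proves the claim. By the claim and interior estimates, the unit ball of $\mathcal X_b$ is totally bounded for $|\cdot|_*$.

The operator $Tf:=f_{1/2}$ satisfies
$$\|T^kf\|_b\le C\,2^{kb}\|f\|_b+C_k|f|_*.$$
By Hennion's theorem \cite{He}, such an inequality, with a totally bounded second norm, implies that the essential spectral radius of $T$ is at most $2^b$. Pick a circle of radius in $(2^b,2^\beta)$ that avoids the spectrum. Let $P$ be the spectral projection onto the part inside it; then ${\rm Id}-P$ has finite rank. For $f\in\mathcal X_\beta$ we have $\|T^{-k}f\|_b\le2^{-k\beta}\|f\|_\beta$, and so $Pf=T^kPT^{-k}f\to0$. Thus $\mathcal X_\beta$ is finite dimensional.

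Rescalings act on $\mathcal X_\beta$ as $f_t=t^{-A}f$ for some matrix $A$. We choose $a$ in the stated interval, different from the real parts of the eigenvalues of $A$. Then $\V$ is the real part of the sum of the generalized eigenspaces with ${\rm Re}\,\alpha>a$. The last assertion of the lemma follows, since it says that $t^ap_t$ stays bounded as $t\searrow0$.

Let $g$ be an eigenfunction of $A$ that does not depend on $\tau$. We claim that its eigenvalue satisfies ${\rm Re}\,\alpha\le1+\beta$. Since $g$ is bounded near the axis, the degree $m:=1+\gamma-{\rm Re}\,\alpha$ of $|g|$ is nonnegative. Suppose that $m=\vartheta(\gamma-\beta)$ with $\vartheta<1$. By the concavity of $t\mapsto t^\vartheta$,
$$\cL(q^\vartheta)\ge(1-\vartheta)\,q^\vartheta\cL1>0.$$
Multiply $g$ by a complex number so that ${\rm Re}\,g$ touches $q^\vartheta$ from below. This contradicts $\cL g=0$, and the claim is proved.

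Finally, vertical translations preserve the finite-dimensional space $\mathcal X_\beta$, so $\partial_\tau$ acts on it. It maps the generalized eigenspace of $\alpha$ into that of $\alpha+1$. If $\partial_\tau f\ne0$ for some $f\in\V$, the last nonzero derivative would produce a $\tau$-independent eigenfunction with ${\rm Re}\,\alpha>1+a$. This contradicts the claim.
\end{proof}

We extend each $p\in\V$ to $\R^n\setminus\{0\}$ by nearest-point projection on spheres and a fixed angular cutoff. The extension commutes with rescalings. For a fixed norm $\|\cdot\|$ on $\V$,
\begin{equation}\label{pb}
[p]_\mu\le C\|p\|,\qquad |p(x)|\le C\|p\|\,\la x\ra^{1+\gamma-a},\qquad \|p_t\|\le Ct^{-a}\|p\|\quad\text{for }t\ge1.
\end{equation}

\section{Proof of Theorem \ref{T1}}\label{S4}

Let $D:=d-f_*=d+\tau q$. Our approximate solution is
$$E_*:=\{D<0\}=\{\tau<-d/q\},$$
the subgraph of a function of degree $1+\beta$. Let $\omega_\rho:=\la\cdot\ra_\rho^{1+\gamma-a}$. We measure the distance of a set $E$ from $E_*$ by
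$$M(E,\rho):=\mathop{\rm ess\,sup}_{E\triangle E_*}\ |D|/\omega_\rho.$$
The aim is to find an entire minimizer with $M(E,\rho)\le1$ for some $\rho$.

\subsection*{Step 1: linearization}
Let $t_k\to\infty$, and set $\sigma_k:=t_k^{-\beta}$, $\delta_k:=t_k^{-a}$ and $D_k:=d-\sigma_kf_*$. By the choice of $a$, we have $\sigma_k^{1+\kappa}=o(\delta_k)$. Let $E_k$ be minimizers in balls that invade $\R^{n+1}$, such that
\begin{equation}\label{hyp}
|D_k|\le\delta_k\,\omega_1\ \text{ in }E_k\triangle\{D_k<0\},\qquad
m_k:=\mathop{\rm ess\,sup}_{E_k\triangle\{D_k<0\}}|D_k|/\eta_1\ge c\,\delta_k.
\end{equation}
We claim that, along a subsequence and away from the axis,
\begin{equation}\label{weak}
\delta_k^{-1}\big(\chi_{E_k}-\chi_{\{D_k<0\}}\big)\rightharpoonup f\varphi\,\mathcal H^n|_\Sigma\qquad\text{for some }f\in\V\setminus\{0\}.
\end{equation}

A weak limit of this form, with $|f|\le\omega_1$, exists by \eqref{hyp}. For $X\in\Sigma$, let $\overline f(X)$ be the upper limit of $D_k(Y)/\delta_k$ as $k\to\infty$ and $\overline{E_k}\ni Y\to X$. Let $\underline f(X)$ be the lower limit for $Y\in\overline{E_k^c}$. Then $\underline f\le f\le\overline f$.

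Let $\zeta_\varrho$ be a smooth, radial, nonincreasing cutoff, equal to $1$ in $B_{\varrho/2}$ and supported in $B_\varrho$. For $X\in\Sigma$ define
$$F^\varrho(X):=2\int_\Sigma\big((1-\zeta_\varrho)K\big)(X-Y)\,f\varphi\,d\mathcal H^n_Y.$$
Let $\cL^\varrho g$ be defined as $\cL g$, with the term $g(Y)\varphi(Y)$ multiplied by $\zeta_\varrho(X-Y)$. We first show that
\begin{equation}\label{sub}
\cL^\varrho g(X)\le F^\varrho(X)\quad\text{whenever a smooth $g$ touches $\overline f$ from above at $X$ in $B_{2\varrho}(X)$},
\end{equation}
for $\varrho<|x|/4$. We may assume that the contact is strict. Then there are $X_k\to X$ and $c_k\to0$ such that $G_k:=\{D_k<\delta_k(g+c_k)\}$ touches $E_k$ from outside at $X_k$ in $B_\varrho(X_k)$. Here $g$ is extended with compact support. Averaging Lemma \ref{visc} over the radius gives
$$H[G_k](X_k)-2\int\big((1-\zeta_\varrho)K\big)(X_k-Y)\,(\chi_{E_k}-\chi_{G_k})(Y)\,dY\le0.$$
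By Lemma \ref{lin} and $\cL f_*=0$, the first term is $\delta_k\cL g(X)+o(\delta_k)$.

For the integral, take $\mathcal G$ as in the proof of Lemma \ref{lin}, with $\eps=C\sigma_k$. As in \eqref{out}, the complement of $\mathcal G$ contributes $O(\sigma_k^{1+\kappa_0})=o(\delta_k)$. In $\mathcal G$, the set $E_k\triangle G_k$ lies in a normal layer over $\Sigma$ of thickness at most $C\delta_k\eta_1\varphi$, and $\eta_1\varphi$ is integrable against $(1-\zeta_\varrho)K$. So we may divide by $\delta_k$ and pass to the limit, which gives \eqref{sub}. The reverse inequality holds for $\underline f$.

Fix a coordinate ball $U$ compactly contained in $\Sigma$. In $U$, for small $\varrho$, the function $F^\varrho$ is smooth, $|F^\varrho|\le C\varrho^{-1-s}$ and $\cL^\varrho1\ge c\varrho^{-1-s}$. By the Lax--Milgram theorem, the maximum principle and interior regularity, the problem $\cL^\varrho g^\varrho=F^\varrho$ in $U$, with zero exterior datum, has a solution that is smooth in $U$ and bounded independently of $\varrho$.

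Given $X_0\in U/2$, let $W:=\theta+C_1|X-X_0|^2$, with $C_1$ large and independent of $\varrho$. Then
$$\cL^\varrho W\ge c\varrho^{-1-s}W-C\varrho^{1-s}.$$
By \eqref{sub}, $g^\varrho+W$ cannot touch $\overline f$ from above if $\theta>C\varrho^2$. Arguing in the same way for $\underline f$, we obtain
$$g^\varrho-C\varrho^2\le\underline f\le\overline f\le g^\varrho+C\varrho^2\qquad\text{in }U/2.$$
Hence $\underline f=\overline f=f$. Moreover, the function $\hat g$ equal to $g^\varrho$ in $U/2$ and to $f$ elsewhere satisfies $\cL\hat g=O(\varrho^{1-s})$ in $U/4$. Letting $\varrho\searrow0$, we find $\cL f=0$ in the sense of distributions. So $f$ is smooth, and $f\in\V$.

It remains to check that $f\ne0$. Since $\omega_1/\eta_1\to0$ at infinity, \eqref{hyp} shows that one of the sets $\{D_k<\pm m_k\eta_1\}$ touches $E_k$ at a point $X_k$ of a fixed ball. By Lemmata \ref{visc} and \ref{bar}, $|x_k|\ge r_0$. At a limit point of the $X_k$ we then have $|f|\ge c$. This proves \eqref{weak}.

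\subsection*{Step 2: a family of Dirichlet problems}
For $R$ large and $p\in\V$, let $E_{R,p}$ be the solution given by Lemma \ref{Dir} in $\Omega_R$ with datum
$$\{D<p\}=\{\tau<(p-d)/q\}.$$
We record three properties of this family.

First,
\begin{equation}\label{P1}
\rho\le R\ \text{ and }\ M(E_{R,p},\rho)\le1\quad\Longrightarrow\quad\|p_R\|\le CR^{-a}.
\end{equation}
Indeed, take $x\in\partial\C$ with $R<|x|<2R$. Over $x$, the set $E_{R,p}\triangle E_*$ is the segment from $\tau=0$ to $\tau=p(x)/q(x)$, and $D=\tau q$ on it. The segment cannot reach $|\tau|=R$, where $|D|/\omega_R\ge cR^{a-\beta}>1$. At its endpoint we thus get $|p(x)|\le CR^{1+\gamma-a}$.

Second, if $\|p_R\|\le CR^{-a}$, then
\begin{equation}\label{P2}
|D-p|\le CR^{a-\beta(1+\kappa)}\,\omega_R\qquad\text{in }E_{R,p}\triangle\{D<p\}.
\end{equation}
To see this, let $F:=f_*+p$ and $t\ge R/r_0$. By \eqref{pb}, $[F_t]_\mu\le Ct^{-\beta}$. Let $\delta$ be the supremum of $(D-p)/\eta_t$ on $\overline{E_{R,p}}$. If $\delta>0$, it is attained at a point $X\in\overline{\Omega_R}$. The exterior datum misses a neighborhood of $X$, so $E_{R,p}$ is inner minimizing there. Since $|x|\le r_0\la X\ra_t$, Lemmata \ref{visc} and \ref{bar}, rescaled by $t$, give $\delta\le Ct^{-\beta(1+\kappa)}$. The complement is treated in the same way. Choosing $t=\la Y\ra_R/r_0$ at each point $Y$ proves \eqref{P2}.

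Third, $M(E_{R,p},\rho)$ is continuous in $(p,\rho)$. Continuity in $\rho$ is clear, and Lemma \ref{Dir} gives lower semicontinuity in $p$. The part of the supremum outside $\Omega_R$ is continuous in $p$, because $p/\omega_\rho\to0$ at infinity. Suppose then that $p_k\to p$, and that points $X_k\in\overline{E_{R,p_k}}\cap\overline{\Omega_R}$ converge to some $X$ with $D(X)>M(E_{R,p},\rho)\,\omega_\rho(X)$. A small ball around $X$ misses $E_{R,p}$ and, for large $k$, the exterior datum of $E_{R,p_k}$. Hence $E_{R,p_k}$ is inner minimizing in this ball, and the density estimate contradicts the $L^1$ convergence. The same argument applies to the complements.

\subsection*{Step 3: an a priori estimate}
Let $p^1,\dots,p^N$ be a basis of $\V$. By Lemma \ref{fin}, these functions stay independent in $\{1<|x|<2\}$. So there are continuous functions $\psi_i$, compactly supported in this region, with $\int_\Sigma\psi_i\,p^j\varphi\,d\mathcal H^n=\delta_{ij}$. We set
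$$\Pi(E,\rho):=\sum_{i=1}^N\Big(\int\psi_i\,\big(\chi_{E/\rho}-\chi_{E_*/\rho}\big)\Big)\,p^i\in\V.$$
We claim that there is $\rho_0$ such that
\begin{equation}\label{gap}
R\ge\rho\ge\rho_0\ \text{ and }\ \Pi(E_{R,p},\rho)=0\quad\Longrightarrow\quad M(E_{R,p},\rho)\notin[1/2,1].
\end{equation}

Suppose not, and take counterexamples $(R_k,\rho_k,p_k)$ with $\rho_k\to\infty$. Choose points $X_k$ of the symmetric difference where $|D|\ge\omega_{\rho_k}/4$, and let $t_k:=\min\{\la X_k\ra_{\rho_k},R_k\}$. We show that $E_k:=E_{R_k,p_k}/t_k$ satisfies \eqref{weak} along a subsequence.

If $t_k/R_k\to0$, then \eqref{hyp} holds and Step 1 applies. Otherwise we may assume that $t_k\ge cR_k$. By \eqref{P1}, $t_k^a(p_k)_{t_k}$ converges to some $f\in\V$. By \eqref{P2}, the convergence in \eqref{weak} holds with this $f$. If $f$ were zero, \eqref{pb} and \eqref{P2} would give $|D(X_k)|=o(\omega_{R_k}(X_k))$. This is false, since $\la X_k\ra_{\rho_k}\ge cR_k$.

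Now we may assume that $\rho_k/t_k\to\bar\rho\in[0,1]$. If $\bar\rho=0$, the bound $M\le1$ gives $|f|\le|X|^{1+\gamma-a}$ on $\Sigma$, and so $f=0$ by Lemma \ref{fin}. If $\bar\rho>0$, the condition $\Pi=0$ passes to the limit and gives $f_{\bar\rho}=0$. Both cases contradict \eqref{weak}. This proves \eqref{gap}.

\subsection*{Step 4: the degree argument}
Fix $R$ large. By Step 2, the set
$$\mathcal U:=\big\{(p,\rho)\in\V\times[\rho_0,R]:M(E_{R,p},\rho)<1\big\}$$
is bounded and relatively open. The map $(p,\rho)\mapsto\Pi(E_{R,p},\rho)$ is continuous, and by \eqref{gap} it does not vanish on the relative boundary of $\mathcal U$. Hence its Brouwer degree on the slice $\mathcal U_\rho$ does not depend on $\rho$.

By \eqref{P2}, $0\in\mathcal U_R$. For $\rho=R$ the map only involves the exterior datum. By \eqref{P1} and the choice of the $\psi_i$, it satisfies
$$\|\Pi(E_{R,p},R)-p_R\|\le\|p_R\|/2\qquad\text{for }p\in\mathcal U_R,$$
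if $R$ is large. So the degree is $1$, and $\mathcal U_{\rho_0}$ is not empty. (If $\V=\{0\}$, this follows from \eqref{gap} and continuity in $\rho$.)

We choose $p\in\mathcal U_{\rho_0}$ and let $R\to\infty$. A subsequence of the sets $E_{R,p}$ converges to a minimizer $E$ in $\R^{n+1}$. It is the subgraph of a function $u:\R^n\to[-\infty,+\infty]$, and
\begin{equation}\label{fin2}
|d+\tau q|\le\omega_{\rho_0}\qquad\text{in }E\triangle E_*.
\end{equation}
In particular $E/R\to\C\times\R$ as $R\to\infty$.

\subsection*{Step 5: $u$ is locally bounded}
As $t\to+\infty$, the sets $E-te_{n+1}$ decrease to a minimizer $P\times\R$. If $|P|=0$, the density estimate shows that $u$ is locally bounded above. Suppose instead that $|P|>0$, and replace $P$ by $\overline P$. Using \eqref{fin2} at height $\tau=|x|$, we get
\begin{equation}\label{Pin}
d(x)\le-c\,|x|^{1+\gamma-\beta}\qquad\text{for all large }x\in P.
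\end{equation}

We claim that $\{d<\lambda(1-q_0)\}$ has positive curvature at all its boundary points, provided that $0<\lambda\le\lambda_0$ with $\lambda_0$ small. For $|x|\le r_1$, with $r_1$ small, this follows from \eqref{SF} and Lemma \ref{Lip}, used with parameter $C\lambda|x|^{\gamma-\beta_0}$. For $|x|\ge r_1$ we rescale by $|x|$. We obtain a set $\{d<f\}$ with
$$[f]_0\le C\lambda|x|^{-1-\beta_0}\qquad\text{and}\qquad\cL f\ge c\lambda|x|^{-1-\beta_0}\ \text{ on the unit scale},$$
and Lemma \ref{lin} proves the claim.

After a dilation, the claim says that $\{d+Bq_0<A\}$ has positive curvature whenever $B>0$ and $A\ge C_0B^{(1+\gamma)/(1+\beta_0)}$. Since $\beta_0>\beta-1$, \eqref{Pin} shows that $d+Bq_0$ attains its maximum on $P$. By Lemma \ref{visc},
$$d+Bq_0\le C_0B^{(1+\gamma)/(1+\beta_0)}\qquad\text{in }P,\quad\text{for every }B>0.$$
Choosing $B=\theta|x|^{1+\beta_0}$ with $\theta$ small, we find $d\le-c|x|^{1+\gamma}$ in $P$.

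Consequently, every translate of $P$ satisfies \eqref{Pin}. The argument just given then shows that every translate of $P$ lies in $\{d\le0\}$, which is absurd. Hence $u$ is locally bounded above. The lower bound follows in the same way from $E^c$. This completes the proof of Theorem \ref{T1}.

\section{Proof of Theorem \ref{T2}}\label{S5}

We write $x=(\xi,z)$, $r:=|\xi|$ and $Q:=r^2-z^2$, so that the cone is $\{Q<0\}$. We use functions $K=r^{-4-s}k(|z|/r)$. The standard kernel corresponds to $k(p)=(1+p^2)^{-(4+s)/2}$. The idea is to put a large mass on slopes $p$ slightly smaller than $1$.

\subsection*{Step 1: a formula for the curvature}
Let $x$ be a boundary point of $G=\{r^2<z^2+m(z)\}$, with $r>0$. Write the other points as $x+t(e,p)$, with $t\in\R$, $e\in S^2$ and $p>0$. The measure $K\,dx'$ becomes $k(p)|t|^{-1-s}\,dt\,de\,dp$, and $v:=e\cdot\xi/r$ is uniformly distributed in $[-1,1]$. The point $x+t(e,p)$ lies in $G$ if and only if $tv<t\,\Xi(t)$, where
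$$\Xi(t):=\frac1{2r}\Big(2pz-(1-p^2)t+\frac{m(z+pt)-m(z)}t\Big).$$
Denoting by $[\,\cdot\,]$ the truncation to $[-1,1]$, we get
\begin{equation}\label{HG}
H_K[G](x)=4\pi\int_0^\infty k(p)\int_0^\infty\big([\Xi(-t)]-[\Xi(t)]\big)\,t^{-1-s}\,dt\,dp.
\end{equation}

Let $H^Q_K(x)$ be the curvature of $\{Q<Q(x)\}$ at $x$. Here $m$ is constant, and $[\zeta+t]-[\zeta-t]$ is the measure of $\{v\in[-1,1]:|v-\zeta|<t\}$. Hence
\begin{equation}\label{HQ}
H_K^Q(x)=r^{-s}\int_0^\infty w(p)\,\Psi\big(p|z|/r\big)\,dp,
\end{equation}
where
$$w(p):=\frac{4\pi}{2^ss}\sgn(1-p)\,|1-p^2|^s\,k(p),\qquad\Psi(\zeta):=\int_{-1}^1|v-\zeta|^{-s}\,dv.$$
A similar ray formula is used in \cite{P}. Since $\Psi'(\zeta)=(1+\zeta)^{-s}-|1-\zeta|^{-s}$ is locally integrable, for every kernel of our form $H_K^Q$ is bounded on the unit sphere and Lipschitz near the cone.

\subsection*{Step 2: the kernel, and the inside of the cone}
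For $\varrho:=r/|z|\in[0,1]$, formula \eqref{HQ} reads
$$|z|^sH^Q_K=\int_0^\infty w(p)\,S_p(\varrho)\,dp,\qquad S_p(\varrho):=\int_{-1}^1|p-\varrho v|^{-s}\,dv.$$
The function $S_1$ is strictly increasing, by convexity, and $S_p\to S_1$ uniformly as $p\to1$. Moreover,
$$\varrho S_p'=(p+\varrho)^{-s}+|p-\varrho|^{-s}-S_p\ge1$$
when $p$ and $\varrho$ are both close to $1$. So there is $c_1>0$ such that
\begin{equation}\label{Sp}
S_p(\varrho)\le\big(1-2c_1(1-\varrho)\big)S_p(1)\qquad\text{for }\varrho\in[0,1]\text{ and $p$ close to }1.
\end{equation}
For large $p$, instead, $w\le0$ and $|S_p'|\le CS_p(1)/p$.

Take a smooth $k\ge0$ with compact support far from the origin, add a small multiple of the standard kernel, and normalize. This gives a kernel $K_1$ such that
\begin{equation}\label{K1}
|z|^sH^Q_{K_1}\le-1+c_1(1-\varrho)\quad\text{if }|z|\ge r,\qquad r^sH^Q_{K_1}\ge-1-L(1-b)\quad\text{if }b:=|z|/r\le1,
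\end{equation}
for some $L>0$.

Next, let $\pi_\eps$ be a smooth probability density supported in $(1-2\eps,1-\eps)$. Define $K_2\ge0$ by $w_2:=\pi_\eps/\Psi$. Its mass $A:=4\pi\int k_2\,dp$ tends to infinity as $\eps\searrow0$. Our kernel is $K:=K_1+K_2$, with $\eps$ small. Since $S_p(1)=\Psi(p)$, \eqref{Sp} and \eqref{K1} give
\begin{equation}\label{in}
|z|^sH^Q_K\le-c_1(1-\varrho)\qquad\text{if }|z|\ge r.
\end{equation}
This is \eqref{SF} inside the cone, with $d=Q$ and $\gamma=1$.

\subsection*{Step 3: the outside of the cone}
For $b\le1$, \eqref{HQ} and \eqref{K1} give
\begin{equation}\label{outQ}
r^sH^Q_K\ge\int\pi_\eps(p)\Big(\frac{\Psi(pb)}{\Psi(p)}-1\Big)dp-L(1-b).
\end{equation}
From the formula for $\Psi'$,
\begin{equation}\label{gain}
\Psi(pb)-\Psi(p)\ge p\,(1-b)\big((2\eps+1-b)^{-s}-1\big)\qquad\text{for }p\in(1-2\eps,1).
\end{equation}
So the hyperboloid $\{Q=1\}$ has positive curvature far from its neck. We correct the neck by a small deformation.

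With $r=\la z\ra$ and $b=|z|/\la z\ra$, let
$$f(z):=2\la z\ra^{1-s}\Big(\frac{\Psi(b)}{\Psi(1)}-1-L(1-b)\Big).$$
As $|z|\to\infty$ we have $f(z)\sim c|z|^{s-1}$ with $c>0$, and so $\int f=+\infty$. Hence there is an even $\phi\in C_c^\infty(\R)$ with $\int\phi=0$ and $\phi+f\ge c\la z\ra^{s-1}$. Consider the one-dimensional fractional Laplacian
$$\Lambda g(z):=\int_0^\infty\big(2g(z)-g(z+t)-g(z-t)\big)\,t^{-2-s}\,dt.$$
Its fundamental solution is a negative multiple of $|z|^s$. Convolving it with $\phi$, we obtain an even $g_0$ with $\Lambda g_0=\phi$ and $|D^jg_0|\le C\la z\ra^{s-2-j}$ for $j\le2$. Cutting $g_0$ off at a large radius $R$ changes $\Lambda g_0$ by $O((R+|z|)^{-2})$. Thus there is an even $g\in C^\infty_c(\R)$, independent of $\eps$, such that
\begin{equation}\label{g}
\Lambda g+f>0\qquad\text{in }\R.
\end{equation}

Let $G:=\{r^2<z^2+1+g(z)/A\}$. For $x\in\partial G$ we compare $G$ with the quadric through $x$, and write
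$$H_K[G](x)=H^Q_K(x)+e_1+e_2,$$
where $e_i$ comes from $K_i$. The proof of Lemma \ref{Lip}, applied to $Q$ in $\R^4$, gives $|e_1|\le CA^{-1}r^{-2-s}$. In \eqref{HG}, the deformation adds $(g(z+pt)-g(z))/(2rAt)$ to $\Xi(t)$. We distinguish two ranges of $z$.

If $|z|$ is large, the added term vanishes for $|t|\le|z|/2$. Since the truncation is $1$-Lipschitz, $|e_2|\le Cr^{-2-s}$ with $C$ independent of $\eps$. Also $1/(2r^2)\le1-b\le1/r^2$. By \eqref{outQ} and \eqref{gain}, there is $Z$ such that
$$H_K[G]\ge r^{-2-s}\qquad\text{for }|z|\ge Z\text{ and all small }\eps.$$

If $|z|\le Z$, no truncation occurs in \eqref{HG} for $|t|\le c/\eps$ and $p$ in the support of $k_2$. Hence $e_2\to\Lambda g(z)/(2\la z\ra)$ uniformly as $\eps\searrow0$. By \eqref{outQ},
$$H_K[G]\ge\frac{\Lambda g(z)+f(z)}{2\la z\ra}-o(1),$$
which is positive for small $\eps$ by \eqref{g}.

We now fix $\eps$ small, so that
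\begin{equation}\label{outG}
H_K[G]\ge c\,|x|^{-2-s}\qquad\text{on }\partial G.
\end{equation}
Define $d:=Q$ where $Q\le0$. Where $Q>0$, define $d>0$ by
$$Q=d\,\big(1+A^{-1}g(z/\sqrt d)\big).$$
For $A$ large, the right-hand side has positive derivative in $d$, and $d=Q$ near the cone. So $d$ is smooth away from the origin, homogeneous of degree $2$, and has nonvanishing gradient. Its positive sublevel sets are the dilates of $G$. By \eqref{in} and \eqref{outG}, it satisfies \eqref{SF} with $\gamma=1$. This proves Theorem \ref{T2}.

\begin{proof}[Proof of Corollary \ref{Cor}]
Let $K'$ be the kernel of Theorem \ref{T2}, and let $c_s|x|^{-4-s}$ be the marginal of $|X|^{-5-s}$. Take an even $\zeta\in C_c^\infty(\R)$ with $\zeta\ge0$ and $\int\zeta=1$. For small $\theta>0$,
$$K(x,\tau):=\theta|X|^{-5-s}+\big(K'(x)-\theta c_s|x|^{-4-s}\big)\,|x|^{-1}\zeta(\tau/|x|)$$
is a kernel on $\R^5$. It is even in $\tau$ and its marginal is $K'$, so Theorem \ref{T1} applies.
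\end{proof}

\end{document}
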